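\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\O{\mathcal O}\def\P{\mathcal P}\def\G{\mathcal G}\def\S{\mathcal S}
\def\T{\mathcal T}\def\M{\mathcal M_K}\def\ZZ{\mathcal Z}
\def\N{\mathrm N}\def\e{\epsilon}\def\kk{\mathsf k}\def\mm{\mathsf m}

\title[Sarnak's Conjecture on number fields]{Sarnak's Conjecture on arbitrary number fields: short boxes and almost all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Sun proved that aperiodic multiplicative functions on the integers of a number field $K$ are orthogonal to nilsequences on boxes of side $N$. For strongly aperiodic functions we prove this on almost all sub-boxes of side $(\log N)^\eta$, for any $\eta>0$, with the nilsequence allowed to depend on the sub-box. We deduce that a bounded multiplicative function satisfies Sarnak's Conjecture on $K$, for all systems of zero entropy and along a set of scales of logarithmic density one, if and only if it is strongly aperiodic. The conjectures of Chowla and Elliott of every order hold on $K$ in the same sense. The results are unconditional and apply to the M\"obius function of every number field.
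\end{abstract}
\maketitle

\section{Introduction}
\subsection{Sarnak's Conjecture on number fields}
Let $K$ be a number field of degree $D$ with ring of integers $\O$. An integral basis identifies $\O$ with $\Z^D$ and $V=K\otimes\R$ with $\R^D$. Put $R_N=[-N,N]^D\cap\O$. As in \cite{S}, $\M$ is the set of $\chi\colon\O\to\mathbb C$ with $|\chi|\le1$ and $\chi(mn)=\chi(m)\chi(n)$ whenever $m,n$ have coprime norms. The function $\chi$ is \emph{aperiodic} if $\sup_P|\E_{n\in R_N}1_P(n)\chi(n)|\to0$, where $P$ ranges over products of $D$ arithmetic progressions. Sun showed that such functions are orthogonal to nilsequences, in the following uniform sense.

\begin{thm}[{Sun \cite[Theorems 1.4 and 8.1]{S}}]\label{sun}
Fix a nilmanifold $G/\Gamma$, a degree $s_0$ and $\e>0$. There is $\e'>0$ such that, for large $N$ and all $\chi\in\M$ with $\sup_P|\E_{R_N}1_P\chi|<\e'$, we have $|\E_{n\in R_N}1_P(n)\chi(n)F(g(n)\Gamma)|<\e$ for all $P$, all polynomial sequences $g$ of degree at most $s_0$, and all $F$ of Lipschitz norm at most $1$.
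\end{thm}

He asked which $\chi$ are orthogonal to all systems of zero entropy \cite[Question 1.3]{S}, and suggested strong aperiodicity as a sufficient condition over $\Q$. We use a mean value form of that condition. Throughout, $\psi$ denotes a unitary character of $V^\times$, with $\psi(0)=0$, and $|\psi|$ is the norm of its derivative at $1$.

\begin{defn}[Strong aperiodicity]
A function $\chi\in\M$ is \emph{strongly aperiodic} if for every $B>0$,
$$\lim_{N\to\infty}\ \sup_{|\psi|\le N^B}\ \sup_P\bigl|\E_{n\in R_N}1_P(n)\chi(n)\psi(n)\bigr|=0.$$
\end{defn}

\begin{thm}[Short boxes and Sarnak's Conjecture]\label{main}
For every number field $K$ and $\chi\in\M$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\chi$ is strongly aperiodic.
\item[(ii)] For every nilmanifold $G/\Gamma$, $F\in C(G/\Gamma)$, $s_0\ge1$, $\eta>0$ and $(\log N)^\eta\le H=H(N)\le N$,
$$\lim_{N\to\infty}\E_{x\in R_N}\sup_{g,P}\bigl|\E_{n\in x+R_H}1_P(n)\chi(n)F(g(n)\Gamma)\bigr|=0,$$
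where $g$ ranges over the polynomial sequences of degree at most $s_0$.
\item[(iii)] There is $\mathcal N\subseteq\mathbb N$ of logarithmic density one such that, for every continuous $\Z^D$-action $T$ of zero topological entropy on a compact metric space $\mathcal Y$ and every $F\in C(\mathcal Y)$,
$$\lim_{N\to\infty,\ N\in\mathcal N}\ \sup_{y\in\mathcal Y,\,P}\bigl|\E_{n\in R_N}1_P(n)\chi(n)F(T^ny)\bigr|=0.$$
\end{enumerate}
\end{thm}

Thus (ii) shortens the boxes in Theorem \ref{sun}, and (iii) replaces nilsystems by all systems of zero entropy. Both hold under the weakest possible hypothesis.

For $K=\Q$, Theorem \ref{sun} is due to Frantzikinakis and Host \cite{FH}. Also for $K=\Q$, Matom\"aki, Radziwi\l\l, Tao, Ter\"av\"ainen and Ziegler \cite{MRTTZ}, building on \cite{MR}, proved (ii) for $H\ge N^\theta$, and for polynomial phases when $H\ge\exp((\log N)^{5/8+\e})$. For linear phases the exponent $5/8$ was lowered to $1/2$ by Walsh \cite{W1} and to $2/5$ by Pilatte \cite{P}. Under GRH, Walsh \cite{W2} treated linear phases when $\log H/\log\log N\to\infty$. For $K\ne\Q$ we know of no earlier result of this kind.

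\subsection{Applications}
The passage from (ii) to (iii) goes through correlations.

\begin{thm}[Elliott's Conjecture at almost all scales]\label{ell}
Let $\chi_1,\dots,\chi_r\in\M$, with $\chi_1$ strongly aperiodic, and let $h_1,\dots,h_r\in\O$ be distinct. There is a set $\mathcal N$ of logarithmic density one such that for every box $\Omega\subset V$,
$$\lim_{N\to\infty,\ N\in\mathcal N}N^{-D}\sum_{n\in N\Omega\cap\O}\chi_1(n+h_1)\cdots\chi_r(n+h_r)=0.$$
\end{thm}

\begin{cor}[M\"obius and Liouville functions]\label{mob}
The M\"obius function $\mu_K$ and the Liouville function $\lambda_K$ of every number field are strongly aperiodic. So they satisfy (ii), (iii) and Theorem \ref{ell}.
\end{cor}

This answers Questions 1.3 and 1.18 of \cite{S} for $\mu_K$ at almost all scales. For $K=\Q$, partial summation gives the logarithmic Chowla and Sarnak conjectures. Over $\Q$, two-point correlations and odd order Liouville correlations were known at almost all scales \cite{T,TT}. The preprint \cite{OA} treats two-point correlations over $\Q$ at all scales.

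\subsection{Methods and organization}
Sections \ref{s2}--\ref{s4} contain background. The Chinese remainder lemma, the description of correlating nilsequences and the reduction in Section \ref{red} adapt ideas of \cite{MRTTZ}. The treatment of a sparse set of frequencies by large primes follows \cite{MR}.

The new ingredients are in Sections \ref{s5} and \ref{s6}. In Section \ref{s5} we show that averaged dilation by primes is a normal operator on piecewise nilsequences. So convolution with small primes lengthens the boxes without destroying the correlation. This lets us use primes larger than the original box, provided that we insert them first. In Section \ref{s6} we show that dilation by primes of size $(\log N)^C$ produces functions with sparse multiplicative spectrum. We climb to larger scales as in Walsh's pyramids \cite{W1}; the importance of doing so with little loss is clear from \cite{W2,P}. An entropy inequality keeps our total loss $o(1)$. We never isolate a single frequency, so we need no expansion estimate.

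Section \ref{s7} proves that (i) implies (ii). Section \ref{s8} deduces the rest by Tao's entropy decrement argument \cite{T}, used as in \cite{TT} and \cite[Proposition 1.7]{MRTTZ}.

\subsection{Open questions}
One expects that $\mathcal N=\mathbb N$ is admissible in Theorems \ref{main} and \ref{ell}. We have not proved this. The exceptional scales enter only in Section \ref{ent}. We obtain no rate of decay, and for $D\ge2$ we do not treat the weights $1/(n_1\cdots n_D)$ of \cite[Question 1.17]{S}.

\subsection{Notations}
For $y\in V$, $\N y$ is the absolute norm, $|y|$ is the largest modulus of a conjugate, and $d^\times y=dy/\N y$. A \emph{shell} of size $Y$ is a set $Y\Omega$, with $\Omega\subset V^\times$ fixed, compact and Jordan measurable. Norms of functions on $\O\setminus\{0\}$ use the weight $1/\N n$, and $(f,F)=\sum f(n)\overline{F(n)}/\N n$. For periodic $\theta$, however, $\|\theta\|_2^2$ is the mean of $|\theta|^2$.

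In Sections \ref{s2}--\ref{s7}, objects may depend on a parameter $X\to\infty$ unless called fixed, and $\ell=\log\log X$. Limits are taken along an ultrafilter. Hence a bounded nonnegative quantity is either $o(1)$ or $\gg1$. All sets and selections are measurable.

\section{Ingredients from algebraic number theory}\label{s2}
\subsection{Primes and dilations}
Fix $0<\varsigma<1/10$. By Mitsui's prime number theorem \cite{Mi}, for large $j$ there is a set $\P_j$ of $\asymp2^{jD}/j$ elements $p\in\O$ with $|2^{-j}p-1|\le\varsigma$, whose norms are distinct rational primes. The letters $p,q$ denote elements of these sets. For $I=[J_1,J_2]$, the probability measure $\lambda_I$ picks $j\in I$ with weight proportional to $1/j$, and then $p\in\P_j$ uniformly. If $J_2\ge2J_1$, then
\begin{equation}\label{atom}\lambda_I(p)\,\N p\ll1/\log(J_2/J_1).\end{equation}
Put $T_pF(n)=F(pn)$. Its adjoint $U_pf(n)=\N p\,1_{p\mid n}f(n/p)$ preserves $\|\cdot\|_1$. Given $\chi\in\M$, let
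$$T_I=\E_{p\sim\lambda_I}\overline{\chi(p)}\,T_p,\qquad U_I=\E_{p\sim\lambda_I}\chi(p)\,U_p.$$
We write $\lambda_j,T_j,U_j$ when $I=\{j\}$.

\begin{lem}[Tur\'an--Kubilius]\label{tk}
If $J_1\to\infty$, $J_2\ge2J_1$ and $2^{J_2}\le Y^{1/4}$, then on a shell of size $Y$ we have $\|U_I\chi-\chi\|_1\ll(\log(J_2/J_1))^{-1/2}+o(1)$.
\end{lem}
\begin{proof}
Let $\nu(n)=\E_p\N p\,1_{p\mid n}$. Then $U_I\chi=\nu\chi$, apart from terms $n=pm$ with $\N p\mid\N m$. Such $m$ lie in one of at most $D$ ideals of norm at least $\N p$, so they contribute $o(1)$. Counting lattice points, $\nu$ has mean $1+o(1)$ and second moment at most $1+\sum\lambda_I(p)^2\N p+o(1)$. Apply \eqref{atom}.
\end{proof}

\subsection{Sparse sets of characters}
\begin{lem}[Sums and integrals]\label{vdc}
For each $B$ there is $c>0$ such that, for fixed $W\in C_c^\infty(V^\times)$, $|\psi|\le Y^B$ and integers $1\le d\le Y^c$,
$$\sum_{n\equiv b\ (d)}W(n/Y)\psi(n)=d^{-D}\int W(y/Y)\psi(y)\,dy+O(Y^{D-c}).$$
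\end{lem}
\begin{proof}
For $|\psi|\le Y^{1/2}$ this is a Riemann sum. Otherwise the integral is negligible, by parts. Choose $r\ge2$ with $Y^{-3/2}<|\psi|Y^{-r}\le Y^{-1/2}$. Locally $\psi(y)$ is a constant times $e(\xi(\log y))$, with $\xi$ linear of norm $\asymp|\psi|$. Along a line $n+d\Z$ the phase has $r$-th derivative $\pm(r-1)!\,d^r\xi(n^{-r})$. Since $y\mapsto y^{-r}$ is a local diffeomorphism, all but $O(Y^{D-c'})$ points satisfy $|\xi((n/Y)^{-r})|\ge Y^{-c'}|\psi|$. These points form $O(1)$ segments on each line. For small $c,c'$, van der Corput's $r$-th derivative test \cite[Theorem 5.13]{Ti} saves a power of $Y$ on each segment.
\end{proof}

Here a \emph{nilsequence} has a fixed nilmanifold, bounded degree and bounded Lipschitz norm.

\begin{defn}[Sparse functions]
A function is \emph{$(B,\e)$-sparse} if it equals $\int_\T\psi(n)\theta_\psi(n)\,d\psi$, where $\T\subseteq\{|\psi|\le X^B\}$ has Haar measure at most $X^\e$, and each $\theta_\psi$ is an integral, of total mass $O(1)$, of nilsequences that are each periodic modulo an integer $d\le X^\e$.
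\end{defn}

\begin{prop}[Two large primes]\label{large}
Given $B,\kappa>0$ there is $\e>0$ with the following property. Let $\Psi$ be $(B,\e)$-sparse and $Y,2^j,2^{j'}\in[X^\kappa,X^2]$. Then $\|T_jT_{j'}\Psi\|_2\ll1$ on a shell of size $Y$. Suppose that $h$ is supported on this shell, $\|h\|_2\ll1$, and $(h,\psi\theta)=o(1)$ uniformly for $|\psi|\le X^B$ and nilsequences $\theta$. Then $(h,T_jT_{j'}\Psi)=o(1)$.
\end{prop}
\begin{proof}
If the $\theta_\psi$ are any combinations of additive characters of order at most $X^{2\e}$, then on a shell of size at least $X^\kappa$,
\begin{equation}\label{samp}\Bigl\|\int_\T\psi\theta_\psi\,d\psi\Bigr\|_2^2\ll\int_\T\|\theta_\psi\|_2^2\,d\psi.\end{equation}
Indeed, insert a smooth majorant, expand the square and apply Lemma \ref{vdc}. Plancherel's theorem on $V^\times$ bounds the main term. The error is $X^{O(\e)-c\kappa}$ times the right side.

Let $m_j(\psi)=\sup_\xi|\E_{p\in\P_j}\overline{\chi(p)}\psi(p)\xi(p)|$, over characters $\xi$ of $(\O/d)^\times$ with $d\le X^\e$. We claim that $\int_\T m_j^2\ll1$. By duality it suffices to bound $\E_p|\int_\T b(\psi)\psi(p)\xi_\psi(p)\,d\psi|^2$ by $O(\int|b|^2)$. Selberg's sieve gives $\nu(n)=\sum_{\mathfrak d\mid n,\,\N\mathfrak d\le X^\e}\lambda_{\mathfrak d}$ with $\lambda_{(1)}=1$ and $\|\nu\|_2^2\ll1/\log X$. As $\nu=1$ on $\P_j$, the claim follows from \eqref{samp} with $\theta_\psi=b(\psi)\xi_\psi\nu$.

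Dilations act on the additive characters of exact order $d$ through $(\O/d)^\times$. So $T_j(\psi\theta_\psi)=\psi\theta'$ with $\|\theta'\|_2\le m_j(\psi)\|\theta_\psi\|_2$, and \eqref{samp} gives the first assertion. The frequencies with $m_j\le\delta$ contribute $O(\delta)$ to $\|T_jT_{j'}\Psi\|_2$. The others have measure $O(\delta^{-2})$, so they contribute $o(1)$ to the pairing with $h$. Let $\delta\to0$.
\end{proof}

\begin{lem}[Large values]\label{lv}
Let $(\log X)^C\le2^j\le(\log X)^{O(1)}$ and $|c_p|\le1$. Consider the $\psi$ with $|\psi|\le X^B$ and $|\E_{p\in\P_j}c_p\xi(p)\psi(p)|\ge1/j$ for some character $\xi$ of $(\O/d)^\times$, $d\le X^\e$. They are covered by $X^{(D+1)\e+B/C+o(1)}$ unit balls.
\end{lem}
\begin{proof}
Fix one of the at most $X^{(D+1)\e}$ characters $\xi$. Let $k$ be minimal with $2^{jk}\ge X^B$, and put $Z=2^{(j+1)k}$. Products of $k$ elements of $\P_j$ are $\gg1/Z$ apart in $V^\times$. By the large sieve, the $2k$-th moment of the average over $|\psi|\le Z$ is
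$$\ll Z^Dk!\,|\P_j|^{-k}\le O(kj)^k\le X^{B/C+o(1)}.$$
The modulus of the average is $O(1)$-Lipschitz in $\psi$. So each large value contributes $j^{-O(k)}=X^{-o(1)}$ to this moment from within a unit ball.
\end{proof}

\subsection{Proof of Corollary \ref{mob}}
It suffices to show that $\sum_{n\equiv b\,(d)}\mu_K(n)\psi(n)W(n/N)=o(N^D)$ for fixed $b,d$ and $W\in C_c^\infty(V^\times)$, uniformly for $|\psi|\le N^B$. Write $(n)=\mathfrak d\mathfrak a$ with $\mathfrak d\mid d^\infty$ and $(\mathfrak a,d)=1$. Large $\mathfrak d$ are rare, so we may fix $\mathfrak d$. Fourier expansion on the idele class group of modulus $d$ gives a combination, of bounded total mass, of smooth sums $\sum_{\N\mathfrak a\asymp N^D}\mu_K(\mathfrak a)\Xi(\mathfrak a)$. Here $\Xi$ is a unitary Hecke character modulo $d$, and archimedean parameters above $Z=N^{B+1}$ have negligible weight.

Coleman's zero-free region \cite{C} states that $L(z,\Xi)\ne0$ for $\Re z\ge1-c(\log Z)^{-2/3}(\log\log Z)^{-1/3}$ when the modulus is fixed and these parameters and $|\Im z|$ are $O(Z)$. As usual this gives $1/L(z,\Xi)\ll(\log Z)^{O(1)}$ for $\Re z\ge1-(\log Z)^{-3/4}$. Shifting the contour saves $\exp(-c(\log N)^{1/4})$. For $\lambda_K$ use $L(2z,\Xi^2)/L(z,\Xi)$. \qed

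\section{Nilmanifolds}\label{s3}
\subsection{Polynomial maps}
Fix $s_0$ and $G/\Gamma$, with $G$ connected and simply connected and lower central series $G^{(i)}$. Let $\G$ be the Lie group of maps $g\colon V\to G$ such that $\log g$ modulo $\log G^{(i+1)}$ is a polynomial of degree at most $is_0$, for every $i$. These are the polynomial maps for the filtration $(G^{(\lceil i/s_0\rceil)})_i$, and they include all polynomial sequences of degree at most $s_0$. Automorphisms of $G$ and affine maps of $V$ preserve $\G$. For $0\ne a\in\O$, $\Gamma_a=\{g\in\G:g(a\O)\subseteq\Gamma\}$ is a lattice in $\G$.

\begin{lem}[Chinese remainder lemma]\label{crt}
There is an integer $e$ with $[\Gamma_a:\Gamma_1]=(\N a)^e$. If $\N a$ and $\N b$ are coprime, then $\Gamma_a\cap\Gamma_b=\Gamma_1$ and $\Gamma_a\Gamma_b=\Gamma_{ab}$.
\end{lem}
\begin{proof}
The automorphism $g\mapsto g(a\,\cdot)$ maps $\Gamma_a$ onto $\Gamma_1$ and scales Haar measure by a fixed integer power of $\N a$. The rest follows from coprimality of the indices.
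\end{proof}

\subsection{States}
Let $\rho=(\log X)^{\eta/2}/X$. The \emph{window} at $x\in V^\times$ is $\{y:|y/x-1|\le\rho\}$, and its \emph{size} is $\rho/|x^{-1}|$. Put $g^x(z)=g(x(1+\rho z))$. Using fixed Euclidean norms, give $V^\times\times\G$ the Riemannian metric
$$\|\dot x/\rho x\|^2+\|(\dot gg^{-1})^x\|^2.$$
Balls in $V^\times$ refer to the first term, so unit balls are comparable to windows. Right translations of $\G$ are isometries, and so are the maps
$$D_a(x,g)=(x/a,\ g(a\,\cdot)).$$
Balls of bounded radius are uniformly bi-Lipschitz to Euclidean ones.

A \emph{state} is a point of $\S=V^\times\times\G/\Gamma_1$. We use the measure $dt=d^\times x\,dg^x$, a constant times $\rho^D$ times the volume. The map $D_p\colon\S\to\S$ is a locally isometric covering of degree $(\N p)^e$. By Lemma \ref{crt}, if $p\ne q$ and $D_pt=D_qt'$, there is a unique state $u$ with $D_qu=t$ and $D_pu=t'$. We call it the \emph{amalgam} of $t$ and $t'$.

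\begin{lem}[No short cycles]\label{girth}
There is a fixed $r_0>0$ such that the following holds. Let $a$ be a product of distinct primes, and let the window at $x/a$ have size tending to infinity.

(a) If $1\ne\gamma\in\Gamma_a$, then $(x,g)$ and $(x,g\gamma)$ are at distance at least $r_0$.

(b) Let $t_0,\dots,t_m=t_0$ be states, with $t_0$ over $x$, and let $mr<r_0$. Suppose that $d(D_{p_i}t_{i-1},D_{p_i}t_i)\le r$, where each $p_i$ is $1$ or a prime factor of $a$. If a prime $p_i$ occurs only once, then $d(t_{i-1},t_i)\le r$.
\end{lem}
\begin{proof}
(a) By compactness of $G/\Gamma$, conjugates of elements of $\Gamma\setminus\{1\}$ stay away from $1$. So if $g\gamma g^{-1}$ is small on the window, then $\gamma=1$ at all points of $a\O$ in it. Hence $\gamma=1$.

(b) Choose representatives $\hat t_i\in V^\times\times\G$ with $\hat t_m=\hat t_0$, and $\gamma_i\in\Gamma_{p_i}$ with $d(\hat t_{i-1}\gamma_i,\hat t_i)\le r$. By (a), $\gamma_1\cdots\gamma_m=1$. So $\gamma_i\in\Gamma_{p_i}\cap\Gamma_{a/p_i}=\Gamma_1$.
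\end{proof}

A set $A\subseteq\S$ has \emph{bounded width} if its part over any unit ball of $V^\times$ is covered by $O(1)$ unit balls. Until the end of Section \ref{s5}, primes are drawn from a measure $\lambda_I$ with $J_1\to\infty$. We assume that all windows still have size tending to infinity after division by any ten of these primes.

\begin{lem}[Sets of bounded width]\label{width}
Let $A$ have bounded width, and put $A_{p,q}=D_p^{-1}A\cap D_q^{-1}A$ for $p\ne q$.

(a) Over each unit ball, $D_p$ is injective on $A$ for all but $O(1)$ primes $p$.

(b) The sets $A_{p,q}$ have uniformly bounded width.

(c) For fixed $\e>0$ there is $A'$ of bounded width, within distance $1$ of $\bigcup A_{p,q}$, such that over each unit ball $A_{p,q}\subseteq A'$ with probability at least $1-\e$.
\end{lem}
\begin{proof}
Work over a unit ball. Cut $A$, over this ball and over each of its quotients by $p$, into $O(1)$ numbered parts of small fixed diameter $r$.

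(a) Suppose that two primes $p,q$ both identify distinct points from the same pair of parts. This gives a cycle with labels $p,1,q,1$. By Lemma \ref{girth}(b), two distinct points of a fibre of $D_p$ are within $r$, contrary to Lemma \ref{girth}(a).

(b) Fix two indices. The $t$ for which $D_pt$ and $D_qt$ lie in the parts with these indices form a set of diameter at most $r$, by Lemma \ref{girth}(b).

(c) Let $E$ be the set of $(p,q)$ for which that set contains a point $t_{p,q}$. If $(p,q),(p,q'),(p',q'),(p',q)\in E$ and the four primes are distinct, then $d(t_{p,q},t_{p',q'})\le2r$ by the same lemma. Consider the pairs of $E$ that are completed in this way by a random $(p',q')$ with probability less than $\e^4$. By Cauchy--Schwarz they have measure at most $\e+o(1)$. A suitable choice of $O_\e(1)$ pairs $(p',q')$ completes all but measure $\e$ of the rest. Take the unit balls about the points $t_{p',q'}$, for all pairs of indices and all balls in a covering of $V^\times$ with bounded overlap. Finally rescale $\e$.
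\end{proof}

\section{Equidistribution properties}\label{s4}
Call $g$ \emph{irrational} at $x$ if no fixed nontrivial horizontal character $\zeta\colon G\to\R$ makes $\zeta\circ g$ the sum of a polynomial bounded on the window and a polynomial integral on $\O$, both of bounded degree. This property survives moving the state a bounded distance. If $D_pt$ is irrational, then so is $t$.

Conversely, if $t$ is irrational, then so is $D_pt$ for all $p$ outside a set of probability $o(1)$. Indeed, suppose that for one $\zeta$ we have $\zeta\circ g=\varepsilon_p+\gamma_p=\varepsilon_q+\gamma_q$, with $\varepsilon_p,\varepsilon_q$ bounded on the window and $\gamma_p,\gamma_q$ integral on $p\O,q\O$. Then $\gamma_p-\gamma_q$ is integral and slowly varying on $pq\O$, so it is an integer constant. By Lemma \ref{crt}, $\gamma_p$ is integral on $\O$, a contradiction. So each $\zeta$ and each bound exclude at most one prime.

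We use the limiting form of Green and Tao's equidistribution and factorization theorems \cite[Theorems 8.6 and 10.2]{GT}; see also \cite[Section 4]{S}. Every $g$ factors as $\varepsilon h\gamma$, where $\varepsilon^x$ is bounded, $\gamma(n)\Gamma$ is rational and periodic with bounded denominators and period, and $h$ is irrational in a fixed connected rational subgroup $J$. For fixed Lipschitz $F$ supported on $|z|\le1$,
\begin{equation}\label{equi}
\rho^{-D}\sum_n\frac1{\N n}F\Bigl(\frac{n/x-1}{\rho},g(n)\Gamma\Bigr)=\int\E_b\int F(z,\varepsilon^x(z)y\gamma(b)\Gamma)\,dy\,dz+o(1).
\end{equation}
Here $b$ runs over a period, and $dy$ is the probability measure on the $J$-orbit. All our $x$ have $|x||x^{-1}|\ll1$ when this is used.

Call $(G/\Gamma,F)$ \emph{reduced} if the centre of $G$ has dimension one and $F$ transforms under it by a nontrivial character. Fix a reduced pair. For $t=(x,g)$ put
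$$\phi_t(n)=\rho^{-D}F\Bigl(\frac{n/x-1}{\rho},g(n)\Gamma\Bigr),\qquad\kk(t,t')=\rho^D(\phi_t,\phi_{t'}).$$
Then $T_p\phi_t=\phi_{D_pt}$. The kernel $\kk$ is bounded and Lipschitz, and vanishes unless the windows meet.

A state is \emph{admissible} if it is irrational or if $G=\R$. The \emph{height} of $x$ is $\ell^{-1}\log(\rho|x|)$. A \emph{region} is a set of $x$ defined by a fixed bound on $|x||x^{-1}|$ and fixed positive upper and lower bounds on the height. A \emph{list} is a set of bounded width over a region, all of whose states are admissible.

\begin{lem}[Correlating states]\label{gram}
Let $A$ be a list and fix $\e>0$.

(a) There is a list $A^\e$ containing every admissible $t'$ with $|\kk(t,t')|\ge\e$ for some $t\in A$.

Over each ball of bounded radius, the following hold for all $p$ outside a set of probability $o(1)$ and all $t,t'\in A$.

(b) $D_pt$ is admissible, and $\kk(D_pt,D_pt')=\kk(t,t')+o(1)$.

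(c) Every admissible $s$ with $|\kk(D_pt,s)|\ge\e$ lies in $D_pA^\e$.
\end{lem}
\begin{proof}
Let $t=(x,g)$ and $t'=(x',g')$ be admissible with $|\kk(t,t')|\ge\e$. We claim that
\begin{equation}\label{rel}g'=\varepsilon\,\sigma(g)\,\gamma,\end{equation}
with $\varepsilon,\gamma$ as above and $\sigma$ a rational automorphism of bounded height. For $G=\R$, factorize $g'-g$. Otherwise factorize $(g,g')$ in $G\times G$. A proper rational subgroup lies in the kernel of a horizontal character, so irrationality forces both projections of $J$ to be onto. Then $J\cap(G\times1)$ is a connected normal subgroup of $G$. If it were nontrivial it would contain the centre, and the integral in \eqref{equi} would vanish. The same applies to $J\cap(1\times G)$. So $J$ is the graph of some $\sigma$, which gives \eqref{rel}. A diagonal argument makes the bounds uniform.

Let $A^\e$ consist of the states related in this way to a state of $A$. They are admissible, and there are $O(1)$ choices of $\sigma$ and $\gamma\Gamma_1$. This proves (a).

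For (b), factorize $(g,g')=\varepsilon h\gamma$. For almost all $p$, dilation by $p$ keeps $h$ irrational, fixes $\varepsilon^x$ and permutes the residues $b$. So it preserves the right side of \eqref{equi}. Lipschitz continuity reduces all pairs $t,t'$ to finite nets.

For (c), apply \eqref{rel} to $D_pt$ and $s$. Then $s$ is the image of the state with polynomial map $\varepsilon(\cdot/p)\,\sigma(g)\,\gamma(\bar p\,\cdot)$, where $\bar p$ inverts $p$ modulo the period of $\gamma$.
\end{proof}

\section{Dilation operators on piecewise nilsequences}\label{s5}
Let $\mathcal H$ be the Hilbert space generated by the functions $f$ supported on a region with $(f,f)\ll\ell$, under $\langle f,f'\rangle=\lim\ell^{-1}(f,f')$. Averages over primes are taken before the limit.

A bounded function $w$ supported on a list is \emph{tame}. Put $\Phi[w]=\int w(t)\phi_t\,dt$. This is bounded in terms of the \emph{local mass} of $w$, the largest volume integral of $|w|$ over a unit ball of $V^\times$. So for coefficients of bounded local mass, convergence in $\ell^{-1}\int|\cdot|\,dt$ implies convergence in $\mathcal H$.

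Let $\ZZ$ be the closed span of the $\Phi[w]$ with $w$ tame, and $\Pi$ the projection onto $\ZZ$. Averaging over small balls shows that Lipschitz $w$ span the same space. Let $\ZZ_\alpha$ be the part supported on heights at least $\alpha$. It contains $\Pi f$ whenever $f$ is supported on those heights. Let $T=T_I$ with $2^{J_2}\le(\log X)^{\alpha/20}$, and put
$$w\star w'(t)=\E_{p,q}1_{p\ne q}\,\chi(p)\,w(D_pt)\,w'(D_qt).$$
By Lemma \ref{width}, $w\star w'$ has bounded local mass, and it is the limit of its restrictions to larger and larger lists.

\begin{thm}[Normality]\label{normal}
(a) $T$ is a contraction from $\ZZ_\alpha$ to $\ZZ$. Its adjoint $S$ satisfies $\|Sv\|=\|Tv\|$ for $v\in\ZZ_\alpha$.

(b) Let $h\in\mathcal H$ be supported on heights at least $\alpha$. Suppose that $\langle h,T\Phi[w\star w']\rangle=0$ for all Lipschitz tame $w,w'$ with $w$ supported on those heights. Then $h\perp T\ZZ_\alpha$.
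\end{thm}
\begin{proof}
(a) Let $\Phi=\Phi[w]\in\ZZ_\alpha$. By Lemma \ref{gram}(b), for almost all $p$ the function $T_p\Phi$ lies in $\ZZ$ and has norm $\|\Phi\|$. The average of $R$ random terms approximates $T\Phi$ within $O(R^{-1/2})$. This proves the first assertion.

Put $u(t)=(\phi_t,\Phi)$ and $u_p(s)=(\phi_s,T_p\Phi)$. By Lemmas \ref{gram} and \ref{width}(a), for every sufficiently large list $A$ we have $|u|\le\e$ on admissible states outside $A$, and
\begin{equation}\label{up}u_p(s)=\sum_{t\in A,\ D_pt=s}u(t)+O(\e)\end{equation}
for admissible $s$. This holds over each ball for almost all $p$, and the sum has at most one term. By Fubini's theorem the exceptions are negligible in the integrals below.

For tame $w_1$ on heights at least $\alpha$, put $S_Aw_1=1_A\E_p\chi(p)\,w_1\circ D_p$. By Lemma \ref{width}(a), the integral and local mass of $1_A\E_p|w_1|\circ D_p$ are at most those of $|w_1|$, up to $o(1)$. So $\Phi[S_Aw_1]$ converges as $A$ increases. Integrating \eqref{up} against $w_1$ identifies the limit:
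\begin{equation}\label{adj}S\Phi[w_1]=\lim_A\Phi[S_Aw_1].\end{equation}
Consequently
$$\|S\Phi\|^2=\lim_{A'}\langle T\Phi[S_{A'}w],\Phi\rangle=\lim_{A'}\E_{p,q}\chi(p)\overline{\chi(q)}\,\frac1\ell\int_{A'}w(D_pt)\,u(D_qt)\,dt.$$
We may discard $p=q$ and replace $u$ by $1_Au$ at cost $O(\e)$. Lemma \ref{width}(c) then removes the restriction to $A'$. On the other hand,
$$\|T\Phi\|^2=\E_{p,q}1_{p\ne q}\,\chi(p)\overline{\chi(q)}\,\frac1\ell\int w(s)\,u_p(D_qs)\,ds.$$
Insert \eqref{up}, and parametrize the pairs $s,s'$ with $D_qs=D_ps'$ by their amalgam $t$. We obtain the same expression up to $O(\e)$.

(b) For $\Phi=\Phi[z]\in\ZZ_\alpha$ and a list $A$, put $y_q=\Phi[z\cdot(1_A\circ D_q)]$ and $M\Phi=\lim_A\E_qy_q$. The limit exists by monotonicity. We claim that
\begin{equation}\label{orth}\lim_A\E_q\langle y_q,\Phi-y_q\rangle=0.\end{equation}
Choose a list $A_1$ such that $\E_q\ell^{-1}\int|z|\,(1_{A\setminus A_1}\circ D_q)\le\e$ for every list $A$. Let $A\supseteq A_1\cup A_1^\e$. If $D_qt\in A_1$ and $D_qt'\notin A$, then $|\kk(t,t')|\le\e+o(1)$ for almost all $q$, by Lemma \ref{gram}(a),(b). This proves \eqref{orth}.

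Hence $\|M\Phi\|^2\le\lim_A\E_q\|y_q\|^2=\langle M\Phi,\Phi\rangle$. So $M$ is well defined and extends to a contraction. By Lemma \ref{gram}(a), $\E_q\overline{\chi(q)}T_qy_q$ tends weakly to $T\Phi$ against $\ZZ$. With Lemma \ref{gram}(b) this gives $\|Tv\|^2\le\langle Mv,v\rangle$ on $\ZZ_\alpha$.

In the definition of $M$ we may replace $1_A$ by Lipschitz tame functions $w'$ with $1_A\le w'\le1$. The convergence in \eqref{adj} is uniform under multiplication of the coefficients by $\E_qw'\circ D_q$. Thus $MS\Phi[w]=\lim_{w'}\Phi[w\star w']$. Put $v=S\Pi h$. The hypothesis gives $\langle v,MS\Phi[w]\rangle=0$, and letting $\Phi[w]\to\Pi h$ gives $\langle v,Mv\rangle=0$. So $Tv=0$, and $\|v\|^2=\langle\Pi h,Tv\rangle=0$.
\end{proof}

\section{Description of states with many relations}\label{s6}
In this section $P=2^j$, $Q=|\P_j|$, and primes are uniform in $\P_j$. Fix a bounded fundamental domain $\mathcal F$ for $G/\Gamma$.

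\begin{defn}[Models]
A \emph{$(B,\e)$-model} is a triple $\tilde t=(x,\tau,\gamma\Gamma_1)$ with $\tau,\gamma\in\G$, subject to two conditions. First, $\tau(0)\in\mathcal F$ and the coefficients of $\log\tau$ are at most $X^B$. Second, $\gamma(0)\in\Gamma$ and $\gamma(n)\Gamma$ is periodic with least integer period $d\le X^\e$. The model \emph{lies over} the state $(x,\tau(\cdot/x)\gamma\Gamma_1)$. We put $D_p\tilde t=(x/p,\tau,\gamma(p\,\cdot)\Gamma_1)$. For $p\nmid d$ we put $p\tilde t=(px,\tau,\gamma(\bar p\,\cdot)\Gamma_1)$, where $p\bar p\equiv1\pmod d$.
\end{defn}

\begin{lem}[Uniqueness]\label{uniq}
Let $\e\le1$. There is $B_1=B_1(B)$ such that a state with $|x^{-1}|\le X^{-B_1}$ has at most one $(B,\e)$-model.
\end{lem}
\begin{proof}
Two models have $\tau(0)=\tau'(0)$, and $(\tau^{-1}\tau')(y/x)\in\Gamma$ for $y\in dd'\O$. If $y/dd'$ is bounded, this element is within $o(1)$ of $1$, so it equals $1$. Hence $\tau=\tau'$, and then $\gamma\Gamma_1=\gamma'\Gamma_1$.
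\end{proof}

\begin{thm}[Consistent models]\label{lift}
There are $B,m_0$, depending only on $K,G/\Gamma,s_0$, and for each $\e>0$ there is $C$, with the following property. Let $P\ge(\log X)^C$. Let $A,A_0$ be sets of bounded width over shells whose windows have size between $P^{m_0}$ and $(\log X)^{O(1)}$. Then there are partial assignments of $(B,\e)$-models $\Lambda(s)$ over $s\in A$ and $\Lambda'(t)$ over $t\in A_0$ such that
$$p\Lambda(D_pt)=\Lambda'(t)$$
for all $(t,p)$ with $t\in A_0$ and $D_pt\in A$, outside a set of $dt\times\lambda_j$-measure $o(1)$.
\end{thm}
\begin{proof}
Let $k=\lfloor B_2\log X/\log P\rfloor$. We take $B_2$ large, then $\delta>0$ small, and then $C$ so large that $\log X\le Q^{\delta/8}$.

\textbf{Step 1: edge laws.} An \emph{edge law} is the law of a random pair $(t,p)$ in which $t$ is a function of $p$ and $s=D_pt$. Put $\alpha=Q\Pr(p\mid s)$ and $\beta=Q\Pr(p\mid t)$. With $H$ denoting entropy, the \emph{defect} is
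$$\Delta=\E\log(\alpha\beta)=2\log Q-H(p\mid s)-H(p\mid t)\ge0.$$
We may assume that the pairs in the theorem have measure $\gg1$. Remove measure $o(1)$ by Lemma \ref{width}(a), and normalize. We get an edge law $\pi_0$. As $A$ and $A_0$ have measure $O(1)$, we have $\E\alpha,\E\beta\ll1$, so its defect is $O(1)$.

An edge law of bounded defect can be \emph{pruned}. Delete the edges with $\alpha\beta>Q^\delta$, recompute $\alpha$ and $\beta$, and repeat indefinitely. Deleting mass $\theta$ removes at least $\theta\delta\log Q$ from the unnormalized defect. Recomputing adds at most $2\theta$, since $-y\log y\le1-y$. So if $\theta$ is the total deleted mass, the normalized limit satisfies
\begin{equation}\label{prune}\alpha\beta\le Q^\delta,\qquad\Delta_{\rm new}\le\Delta-\tfrac12\theta\delta\log Q.\end{equation}

\textbf{Step 2: climbing one level.} Partition the relevant part of $\S$ into \emph{cells} of diameter at most $1/Q$, so that any set of that diameter meets $O(1)$ cells. Let $[t]$ be the cell of $t$. For $i\le k$ we construct an edge law $\pi_i$ of bounded defect with $t\in A_i$. Over each unit ball, $A_i$ will meet at most $M_i=Q^{\dim\S+1+6\delta i}$ cells.

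Prune $\pi_i$, deleting mass $\theta_i$. Sample $s$, and then two conditionally independent edges $(t,p)$, $(t',q)$ above $s$. If $p\ne q$, let $u$ be their amalgam. Let $E_1$ be the event that $p\ne q$ and that $\alpha,\beta\le Q^{2\delta}$ on both edges. Since $\Pr(\alpha\le y)\le y$, and likewise for $\beta$, \eqref{prune} gives $\Pr(E_1^c)\ll Q^{-\delta}$. For each given pair of primes,
\begin{equation}\label{spread}\Pr(p,q,E_1\mid t)\le Q^{4\delta-2}.\end{equation}

A \emph{line} is a pair $(q,c)$ of a prime and a cell. Its \emph{sheets} are the isometric copies of $c$ that make up $D_q^{-1}c$. They are $\gg1$ apart. The triple $(u,p,q)$ joins the lines $(q,[t])$ and $(p,[t'])$. Conditioned on $E_1$, its law is symmetric, and so defines a stationary random walk on lines. Call $(q,c)$ bad if $\Pr(q,[t]=c,E_1)<Q^{-1-\delta}\Pr([t]=c)$. Bad lines have total mass $O(Q^{-\delta})$. From any other line, the next prime takes each value with probability at most $Q^{5\delta-1}$, by \eqref{spread}.

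Run the walk for $L=\lfloor Q^{\delta/2}\rfloor$ steps, through points $u_1,\dots,u_L$. Consecutive points lie over a common line. Say that its prime \emph{switches} if they lie in different sheets. Outside probability $O(Q^{-\delta/2})$, no line is bad and no prime repeats. Consider only such walks. Put $m=\lfloor(i+m_0)/3\rfloor$, and stop at the $m$-th switch if there is one.

Given $u_1$, the sheet containing the stopping point determines the set of switching primes. Indeed, two walks that stop in the same sheet form a cycle, in which we label each non-switching step by $1$. Lemma \ref{girth}(b), with $r=1/Q$, forbids a prime that switches in only one of them. The lemma applies since the windows have size $\gg P^{m_0}(0.9P)^i$ and at most $2m$ primes occur.

The walk stays over a unit ball, so at most $Q^{O(1)}M_i$ sheets can occur. Conditioning on the first step, the probability of $m$ switches is therefore at most
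$$Q^{O(1)}M_i\,(LQ^{5\delta-1})^{m-1}\le1/Q,$$
if $m_0$ is large and $\delta\le1/100$. By stationarity, a given step switches with probability $\ll m/L+Q^{-\delta/2}\ll Q^{-\delta/4}$.

Mark the most likely sheet of each line, and let $E_2$ be the event that $u$ lies in the marked sheets of both its lines. A switch compares two independent samples from a line, so $\Pr(E_1\setminus E_2)\ll Q^{-\delta/4}$.

Let $A_{i+1}$ consist of the $u$ such that, for at least $Q^{1-5\delta}$ primes $p$, we have $D_pu\in A_i$ and $u$ lies in the marked sheet of $(p,[D_pu])$. Over a unit ball at most $QM_i$ such sheets occur, each meeting $O(1)$ cells. So $A_{i+1}$ meets $O(Q^{5\delta}M_i)\le M_{i+1}$ cells. On $E_2$ the pair $(t,q)$ determines $u$. If $u\notin A_{i+1}$, fewer than $Q^{1-5\delta}$ values of $p$ are then possible. By \eqref{spread}, the symmetric event $E=E_1\cap E_2\cap\{u\in A_{i+1}\}$ thus has probability $1-O(Q^{-\delta/4})$.

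Let $\pi_{i+1}$ be the law of $(u,q)$ given $E$. It is an edge law. Given $E$, symmetry yields
$$H(q\mid t)+H(q\mid u)=H(q\mid t)+H(p\mid u)\ge H(q\mid t)+H(p\mid t,q)=H(p,q\mid t).$$
Without the conditioning, $H(p,q\mid t)=H(p\mid t)+H(q\mid s)$. The conditioning lowers this by at most $O(Q^{-\delta/4}\log Q)$. With \eqref{prune} we get
$$\Delta_{i+1}\le\Delta_i-\tfrac12\theta_i\delta\log Q+O(Q^{-\delta/4}\log Q).$$
As $k\le Q^{\delta/8}$, the defects stay bounded and $\sum_{i<k}\theta_i=o(1)$.

\textbf{Step 3: every $t=(x,g)\in A_k$ has a model.} All conjugates of $x$ have size $X^{B_2+1+o(1)}$. Call $\varepsilon\in\G$ \emph{$b$-small at $x$} if $\log\varepsilon(x\,\cdot)$ has coefficients at most $X^b$. Put $Z=Q^{13\delta k}\le X^{13\delta DB_2}$. Choose $g$ with $g(0)\in\mathcal F$. We show by induction on $i$ that
$$g=g(0)\,\varepsilon h\gamma,$$
where $\varepsilon$ is $b_i$-small at $x$, $h$ takes values in $G^{(i)}$, $\gamma\in\Gamma_d$ for an integer $d\le Z^{O(1)}$, and $\varepsilon,h,\gamma$ equal $1$ at $0$. The $b_i\ge1$ will not depend on $B_2$ or $\delta$. The case $i=1$ is trivial.

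Let $b$ be a large multiple of $b_i$, and choose $m\le k$ with $|x|/P^m=X^{b+o(1)}$. At least $Q^{(1-5\delta)m}/m!$ products $a$ of $m$ primes satisfy $D_at\in A_{k-m}$. They have density at least $Q^{-6\delta k}$ in a cube of side $O((2P)^m)$, hence in some subcube of side $Y\asymp P^m/X^2$. On this subcube $x/a$ stays in a unit ball. So for a proportion at least $1/Z$ of its points $a$, the states $D_at$ lie in one cell. Fix one such point $a_0$. With $g_1=g(0)^{-1}g$ we get
$$g_1(ay)=\varepsilon_a(y)\,g_1(a_0y)\,\gamma_a(y),$$
where $\varepsilon_a$ is $O(1)$-small at $x/a_0$ and $\gamma_a\in\Gamma_1$. Putting $y=0$ shows that $c=\varepsilon_a(0)\in\Gamma$. Therefore
$$h(ay)=\bigl[\varepsilon(ay)^{-1}\varepsilon_a(y)\varepsilon(a_0y)c^{-1}\bigr]\cdot c\,h(a_0y)\,c^{-1}\cdot\bigl[c\,\gamma(a_0y)\gamma_a(y)\gamma(ay)^{-1}\bigr].$$

Take $y=dl$ with $l$ a bounded positive integer. The last bracket lies in $\Gamma$. The first is $O(b_i)$-small at $x/a_0$ and equals $1$ at $0$, so it is within $1/X$ of $1$ when $b$ is large enough. Their product is trivial modulo $G^{(i)}$, so by discreteness both lie in $G^{(i)}$.

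Let $\bar h$ be the image of $h$ in $G^{(i)}/G^{(i+1)}$, in lattice coordinates. Conjugation acts trivially there, so $\bar h(adl)-\bar h(a_0dl)$ is within $O(1/X)$ of the lattice. Varying $l$ separates the homogeneous parts $\bar h_\nu$. Thus a fixed integer multiple of $\bar h_\nu(ad)$ is within $O(1/X)$ of a constant modulo $1$, on a proportion $1/Z$ of the subcube. By Weyl's inequality (the abelian case of \cite[Theorem 8.6]{GT}), the coefficients of $\bar h_\nu$ are within $Z^{O(1)}Y^{-\nu}$ of rationals with denominator $Z^{O(1)}$.

Since $Y=|x|X^{-b-2+o(1)}$, $\bar h$ is the sum of a polynomial that is $O(b)$-small at $x$ and a rational polynomial of denominator $Z^{O(1)}$. Lift them to $\log G^{(i)}$ by a rational section, and absorb their exponentials into $\varepsilon$ and $\gamma$. This completes the induction, provided $B_2$ is large compared with all the $b$.

At the end $h=1$. By the Baker--Campbell--Hausdorff formula, $\log(\gamma(n)^{-1}\gamma(n+y))$ is a polynomial of denominator $Z^{O(1)}$ vanishing at $y=0$. So $\gamma(n)\Gamma$ has period $Z^{O(1)}\le X^\e$. We take $\tau=g(0)\varepsilon(x\,\cdot)$, which determines $B$. We also require $B_2>B_1(B)$.

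\textbf{Step 4: descent.} Call a model $\tilde s$ over $s$ \emph{correct} for the edge $(t,p)$ if $p\tilde s$ is defined and lies over $t$. Let $e_i$ be the infimum, over all assignments of models to the states $s$, of the $\pi_i$-probability of not being correct.

At level $k$, the state $t$ has a model $\tilde t$, and $D_p\tilde t$ is the only model over $s$ by Lemma \ref{uniq}. It is correct unless $p$ divides the period of $\tilde t$. At most $\log X$ primes do so, and $H(p\mid t)\ge\log Q-O(1)$. Hence $e_k=o(1)$.

In the notation of Step 2, if $\tilde t$ is correct for $(u,q)$, then $D_p\tilde t$ is correct for $(t',q)$. Given $s$, the primes $p$ and $q$ are independent, so we may choose the best $p$ for each $s$. Thus $e_i\le e_{i+1}+\theta_i+O(Q^{-\delta/4})$, and $e_1=o(1)$.

Let $\Lambda'$ be a nearly optimal assignment for $\pi_1$, and work under the pruned law $\pi_0$. With probability $1-o(1)$, the model $D_p\Lambda'(t)$ is correct for a set of $q$ that has probability at least $0.9$ given $s$ and on which $\alpha\le Q^{2\delta}$. At most one model over $s$ has this property. Indeed, two such models $\tilde s,\tilde s'$ are both correct for some $k$ distinct primes, with product $a$. The states below $a\tilde s$ and $a\tilde s'$ have the same image under every $D_{a/q}$ with $q\mid a$. So they coincide by Lemma \ref{crt}, and $\tilde s=\tilde s'$ by Lemma \ref{uniq}.

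Call this model $\Lambda(s)$. Then $p\Lambda(s)=\Lambda'(t)$ unless $p$ divides the period of $\Lambda'(t)$, which again has probability $o(1)$.
\end{proof}

\begin{thm}[Sparse spectrum]\label{sparse}
There is $B'$, depending only on $K,G/\Gamma,s_0$, and for each $\e'>0$ there is $C$, with the following property. Let $P\ge(\log X)^C$, and let $w,w'$ be Lipschitz tame functions over a shell with windows of size at least $P^{m_0}$. Then $T_j\Phi[w\star w']$ differs from a $(B',\e')$-sparse function by $o(1)$ in $L^1$, on every shell of the same size.
\end{thm}
\begin{proof}
Take $\e$ small compared with $\e'$. Give the space of $(B,\e)$-models the measure $d^\times x\,d\tau$ times counting measure, normalized so that the projection to $\S$ locally preserves measure. Pull back $w,w',\phi_t$ along this projection. In averages over primes we omit those dividing the period.

Let $A$ contain both supports. Apply Theorem \ref{lift} with the set $A_0$ given by Lemma \ref{width}(c), and let the tolerance in that lemma tend to zero slowly. Let $\mm$ be the indicator of $\Lambda(A)$, so $\int\mm\ll1$. For given $t$ and $p$, at most one model $\tilde t$ over $t$, of period prime to $p$, has $\mm(D_p\tilde t)=1$. Outside measure $o(1)$ of the triples $(t,p,q)$ with $t\in A_{p,q}$, this model exists and is the same for $p$ and $q$. Hence
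\begin{gather}
\E_{p,q}\int|w(D_p\tilde t)w'(D_q\tilde t)|\,|\mm(D_p\tilde t)-\mm(D_q\tilde t)|\,d\tilde t=o(1),\label{inv}\\
\Phi[w\star w']=\int\E_{p,q}\chi(p)\,(w\mm)(D_p\tilde t)\,w'(D_q\tilde t)\,\phi_{\tilde t}\,d\tilde t+o(1).\label{push}
\end{gather}
Here and below, errors in functions on $\O$ are dominated by integrals of normalized window indicators with total mass $o(1)$. They remain $o(1)$ in $L^1$ on shells after $T_j$ is applied.

Let $B_3$ be large in terms of $B$. Multiplying $x$ by $1+O(X^{-B_3})$, with $\tau,\gamma$ fixed, changes $w$, $w'$ and $\rho^D\phi_{\tilde t}$ by $o(1)$. So \eqref{inv} and \eqref{push} survive if we convolve $\mm$ in $x$ with the square of a smooth bump at that scale, normalized to have integral one. By Cauchy--Schwarz we then have $\|\nabla_x\sqrt\mm\|_2\ll X^{B_3}$, for invariant derivatives on $V^\times$. Since $|\sqrt{ab}-a|\le|a-b|$, \eqref{inv} lets us replace the coefficient in \eqref{push} by $f_1f_2$, where
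$$f_1=\E_p\chi(p)\,(w\sqrt\mm)\circ D_p,\qquad f_2=\E_q(w'\sqrt\mm)\circ D_q.$$

The functions $w\sqrt\mm$ and $w'\sqrt\mm$ are bounded in $L^2$. Their Fourier transforms in $x$ have norm $o(1)$ on $|\psi|>X^{B_3+1}$. On models of period $d$, the operators $f\mapsto f\circ D_p$ are diagonalized by characters of $V^\times\times(\O/d)^\times$. By Lemma \ref{lv}, $f_i$ is within $o(1)$ in $L^2$ of a function $f_i'$ whose spectrum in $x$ is covered by $X^{(D+1)\e+(B_3+1)/C+o(1)}$ unit balls. These balls do not depend on $\tau$ or $\gamma$.

So $\|f_1f_2-f_1'f_2'\|_1=o(1)$ and $\|f_1'f_2'\|_1\ll1$. The spectrum of $f_1'f_2'$ lies in the sumset $\T$ of the two spectra. This has measure at most $X^{\e'}$ if $C$ is large.

For fixed $\tau,\gamma$, the integral of $f_1'f_2'\phi_{\tilde t}(n)$ in $x$ is a multiplicative convolution with
$$z\mapsto\rho^{-D}F\bigl((z-1)/\rho,\ \tau(z)\gamma(n)\Gamma\bigr),$$
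evaluated at $n$. For each $z$ this is a periodic nilsequence in $n$ times $\rho^{-D}$, and $z$ ranges over a set of measure $O(\rho^D)$. Fourier inversion in $x$ therefore gives a $(B_3+2,\e')$-sparse function. Finally, $T_j$ preserves sparseness.
\end{proof}

\section{Orthogonality of multiplicative functions and nilsequences on short boxes}\label{s7}
We prove that (i) implies (ii). Suppose that $\chi$ is strongly aperiodic and that (ii) fails along a sequence $N=X$. We may take $F$ Lipschitz.

\subsection{Preliminary reductions}\label{red}
Only progressions of bounded step matter, and their congruence conditions expand into linear phases. Choose a suitable grid of cubes of side $2\lfloor H\rfloor+1$. We obtain a bounded function $\Phi_0$ on a shell of size $X$ with $|\sum\chi\overline{\Phi_0}|\gg X^D$. On each cube it is a constant times $e(\xi\cdot n)F(g(n)\Gamma)$, restricted to a box and to the shell. Windows are much smaller than $H$, so almost no window meets a boundary.

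Apply Lemma \ref{tk} with $I=[\beta\ell,\eta\ell/100]$ and $\beta$ small. Then $\chi$ correlates with $T_p\Phi_0$ for some $p\in\P_j$, for $\gg\ell$ values of $j$. Decomposing into windows, we find a region $\mathcal R$ of heights at least $\eta/4$ and a Lipschitz function $F(z,y)$ with
\begin{equation}\label{start}\frac1\ell\int_{\mathcal R}\sup_{g,\xi}\bigl|(\chi,\ e(\xi\cdot n)\phi_{(x,g)})\bigr|\,d^\times x\gg1.\end{equation}

Among all fixed $G/\Gamma,s_0,F$ satisfying \eqref{start}, take one with $\dim G$ minimal. If $G$ is trivial, replace it by $\R$ and use the phase as the nilsequence. Otherwise, by Fourier expansion we may assume that $F$ has a central character. We could factor out the identity component of its kernel, so by minimality the pair is reduced.

Suppose that $G$ is nonabelian. If states that are not irrational, for a fixed $\zeta$ and a fixed bound, contributed $\gg1$ to \eqref{start}, we could write $g=\varepsilon h\gamma$ with $h$ in $\ker\zeta$. By compactness and pigeonholing, we could fix $\varepsilon^x$, a residue class and the value of $\gamma\Gamma$ on it. This would give \eqref{start} for $\ker\zeta$, contrary to minimality. So we may restrict to admissible states.

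Absorb $e(\xi\cdot n)$ into the central coordinate of $g$. Choose a maximal $1$-separated set of $x$ at which the integrand is $\gg1$, and a correlating state over each. Let $w$ be a suitable unimodular constant on a small ball about each chosen state. Then $\Phi=\Phi[w]$ lies in $\ZZ$, and $\langle\chi,\Phi\rangle\ne0$.

\subsection{Inserting primes}
We use Lemma \ref{tk} for three ranges, in the following order.
\begin{itemize}
\item Choose $\beta$ so that $I_1=[\beta\ell,\eta\ell/100]$ satisfies $\langle\chi,T_{I_1}\Phi\rangle\ne0$.
\item Choose $\kappa$ so that $I_2=[2\kappa\log X,\frac1{10}\log X]$ satisfies $\langle U_{I_2}^2\chi,T_{I_1}\Phi\rangle\ne0$.
\item Take $\e'$ from Proposition \ref{large} for $B'$ and $\kappa$, and then $C$ from Theorem \ref{sparse}. Choose $C'$ so that $I_3=[2C\ell,C'\ell]$ satisfies $\langle U_{I_3}U_{I_2}^2\chi,T_{I_1}\Phi\rangle\ne0$.
\end{itemize}
Below, $j\in I_3$ and $j',j''\in I_2$ carry the weights from $\lambda_{I_3}$ and $\lambda_{I_2}$. For a sufficiently large region $\mathcal R'$ of heights at least $\eta/5$, put
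$$f=\E_{j,j',j''}U_jU_{j'}U_{j''}\bigl(\chi\,1_{2^{-j-j'-j''}\mathcal R'}\bigr).$$
Then $\langle f,T_{I_1}\Phi\rangle\ne0$. By \eqref{atom}, for fixed $k$ the function $U_{I_1}^kf(n)$ is bounded by a constant times a power of the number of prime factors of $n$ from the three ranges. That number has bounded moments on shells. So $U_{I_1}^kf\in\mathcal H$.

\subsection{Lengthening the boxes}
Apply Theorem \ref{normal}(a) with $T=T_{I_1}$ and $\alpha=\eta/5$. The vectors $v_k=\Pi U_{I_1}^kf$ satisfy $v_{k+1}=Sv_k$ and $v_1\ne0$. Moreover
$$\|v_k\|^2=\langle v_{k-1},Tv_k\rangle\le\|v_{k-1}\|\,\|v_{k+1}\|.$$
So $v_k\ne0$ for every $k$. The operators $U_p$ commute. Hence $U_{I_1}^kf=\E_jU_jh_j$, where
$$h_j=\E_{j',j''}U_{j'}U_{j''}h_{j,j',j''},\qquad h_{j,j',j''}=U_{I_1}^k\bigl(\chi\,1_{2^{-j-j'-j''}\mathcal R'}\bigr).$$
The function $h_j$ lies in $\mathcal H$ and is supported on heights at least $k\beta/2-C'$. Fix $k$ so that this exceeds $\alpha'=20m_0C'$. Since $v_k\ne0$, there is $j\in I_3$ for which $h_j$ is not orthogonal to $T_j\ZZ_{\alpha'}$.

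\subsection{Invoking the key ingredients}
By Theorem \ref{normal}(b), there are Lipschitz tame $w,w'$ with $\langle h_j,T_j\Phi[w\star w']\rangle\ne0$. Split $w$ into $O(\ell)$ pieces over shells by a partition of unity, and cut off $w'$ accordingly. For one piece, the bounded function $\Psi=T_j\Phi[w\star w']$ is supported on a shell, and
\begin{equation}\label{end}\bigl|\E_{j',j''}(h_{j,j',j''},\,T_{j'}T_{j''}\Psi)\bigr|\gg1.\end{equation}
Restrict $h=h_{j,j',j''}$ to a shell carrying $T_{j'}T_{j''}\Psi$. There $\|h\|_4\ll1$. By Theorem \ref{sparse}, write $\Psi=\Psi'+E$ with $\Psi'$ sparse and $\|E\|_1=o(1)$ on shells.

For $|\psi|\le X^{B'}$ and a nilsequence $\theta$, the pairing $(h,\psi\theta)$ is an average of correlations of $\chi\overline\psi\in\M$ with dilates of $\theta$. These are taken at scales at least $X^{1/2}$, with weights that are uniformly approximable by step functions on boxes. By strong aperiodicity and Theorem \ref{sun}, they are uniformly $o(1)$. So by Proposition \ref{large}, $\Psi'$ contributes $o(1)$ to \eqref{end}.

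An element of size $X^{O(1)}$ has $O(1)$ prime factors from the range $I_2$. So \eqref{atom} gives $\E_{j',j''}\|T_{j'}T_{j''}E\|_1\ll\|E\|_1=o(1)$. Also $\|T_{j'}T_{j''}E\|_2\ll1$ by Proposition \ref{large}. By H\"older's inequality $E$ contributes $o(1)$ as well. This contradicts \eqref{end}. \qed

\section{Consequences of the short box theorem}\label{s8}
\subsection{Proof of Theorem \ref{ell}}\label{ent}
The case $r=1$ is immediate, so let $r\ge2$. Fix $\Omega$ and a small $\e>0$, and take $\varsigma=\e$. Let $c(Y)$ be the mean of $\prod_i\chi_i(n+h_i)$ on $Y\Omega$. If $\sum_jj^{-1}\E_{p\in\P_j}(1-|\chi_i(p)|)=\infty$ for some $i$, then sieving by finitely many of these primes shows that $|\chi_i|$ has mean zero, and we are done. So assume that these sums converge.

Let $X\to\infty$, $Y\in[X,X^2]$, $J=\ell/2D$ and $I=[\beta J,J]$. Let $m$ be uniform in $Y\Omega\cap\O$. For $j\in I$ and $p\in\P_j$, multiplicativity gives
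\begin{equation}\label{dil}\E_m\,\N p\,1_{p\mid m}\prod_i\chi_i(m+ph_i)=c(Y/2^j)\prod_i\chi_i(p)+O(\e)+o(1).\end{equation}

\emph{Removing the divisibility condition.} Round the values of the $\chi_i$ to a finite $\e$-net. Let $\mathbf X_j$ record them on $m+[-2^{j+a},2^{j+a})^D$, with $a$ a large fixed integer. Let $\mathbf Z_j=(m\bmod p)_{p\in\P_j}$. These variables take $\exp(O((\log X)^{1/2}))$ values. So translation invariance and independence of the residues hold up to errors that are negligible in the entropies below. Splitting a cube into $2^D$ cubes gives
$$H(\mathbf X_{j+1}\mid\mathbf Z_{\le j})\le2^DH(\mathbf X_j\mid\mathbf Z_{\le j})+o(1).$$
Telescoping, $\sum_{j\in I}2^{-jD}\mathrm I(\mathbf X_j;\mathbf Z_j\mid\mathbf Z_{<j})\ll_\e1$, where $\mathrm I$ is mutual information.

Let $\Delta_p=\E_m(\N p\,1_{p\mid m}-1)\prod_i\chi_i(m+ph_i)$, with rounded values. Average over shifts of $m$ by $[0,2^j)^D$. This writes $\Delta_p$, up to $o(1)$, as the mean of a bounded function of $(\mathbf X_j,m\bmod p)$ that has mean zero in its second variable. By Pinsker's inequality,
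$$|\Delta_p|^2\ll\mathrm I(\mathbf X_j;m\bmod p\mid\mathbf Z_{<j})+o(1).$$
Information about independent variables is superadditive. Hence $\sum_{j\in I}j^{-1}\E_{p\in\P_j}|\Delta_p|^2\ll_\e1$. For small $\beta$ this gives $\E_{p\sim\lambda_I}|\Delta_p|\le\e$.

\emph{The unrestricted average.} Put $P=2^j$. For a suitable $b$ supported on $\P_j$ with $|b|\ll j$,
$$\Sigma:=\E_{p\in\P_j}\Bigl|\E_m\prod_i\chi_i(m+ph_i)\Bigr|=P^{-D}\sum_yb(y)\,\E_m\prod_i\chi_i(m+yh_i).$$
Write $\partial_zf=f(\cdot+z)\overline f$. For $i=r,\dots,2$, shift $m$ by $-yh_i$ and remove the $i$-th factor by Cauchy--Schwarz. We obtain
$$\Sigma^{2^{r-1}}\ll\E_{y_2,\dots,y_r\in R_{O(P)}}\Bigl|P^{-D}\sum_y\partial_{y_2}\cdots\partial_{y_r}b(y)\Bigr|\,\bigl|\E_m\partial_{(h_1-h_2)y_2}\cdots\partial_{(h_1-h_r)y_r}\chi_1(m)\bigr|+o(1).$$
The first factor has bounded mean square. Indeed, $\P_j$ contains $O(P^{D(r+1)}j^{-2^r})$ parallelepipeds of dimension $r$, by Kai's theorem on linear patterns of prime elements \cite[Theorem 1.1]{K}. The maps $y_i\mapsto(h_1-h_i)y_i$ are injective. So the second factor has mean square $\ll\E_m\|\chi_1\|_{U^r(m+R_H)}^{2^r}+o(1)$, for some $H\asymp P$.

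By the inverse theorem on $\Z^D$ \cite[Theorem 8.5]{S}, a bounded function whose $U^r$ norm on a cube is $\gg1$ correlates there with a nilsequence on a fixed nilmanifold. As $H$ exceeds a fixed power of $\log Y$, Section \ref{s7} gives $\Sigma=o(1)$.

With \eqref{dil} we conclude that $\E_j|c(Y/2^j)|\ll\e$. Integrating over $Y\in[X,X^2]$ against $dY/Y$ shows that $|c|$ has logarithmic mean zero. A diagonal argument over rational boxes gives $\mathcal N$. \qed

\subsection{Proof that (i) implies (iii)}
We use Sarnak's moment argument. Choose one set $\mathcal N$ for Theorem \ref{ell}, valid for all shifts and all tuples of functions $\chi^a\overline\chi^b$ containing $\chi$ or $\overline\chi$. Let $M=H^D$, and let $|a_h|\le1$ for $h\in[1,H]^D$. In the expansion of $\E_{x\in R_N}|\sum_ha_h\chi(x+h)|^{2m}$, every term in which some $h$ occurs exactly once tends to zero along $\mathcal N$. At most $\binom Mmm^{2m}\le(eMm)^m$ terms remain. Take $m=\lfloor\e^2M/e^2\rfloor$. Then the $x$ with $|\sum_ha_h\chi(x+h)|>\e M$ have upper density at most $e^{-m}$ along $\mathcal N$.

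Assume that $|F|\le1$. By zero entropy, the blocks $(F(T^hy))_h$ are all within $\e$ of one of $e^{o(M)}$ vectors. This remains true after restriction to residue classes with moduli at most $1/\e$. Progressions with a larger step contribute $O(\e)$. Take $H$ large, apply the union bound, and average over $x$. This proves (iii). \qed

\subsection{Proof that (ii) or (iii) implies (i)}
Partition $\O$ into dyadic cubes, the one containing $n$ having side $\asymp(1+|n|)^{1/2}$. Fix a degree. On each cube, let $a(n)$ be a polynomial phase of that degree which maximizes $\Re\sum\chi(n)a(n)$. A block of side $H$ at distance at least $H^3$ from $0$ meets $O(1)$ cubes. So $a$ has $H^{O(1)}$ blocks of side $H$, up to any fixed error, and its orbit closure has zero entropy. Hence (iii) gives $\E_{R_N}\chi a\to0$ along $\mathcal N$. Statement (ii), with $H=N^{1/3}$, gives the same along all $N$.

On a shell of size $N$, a character with $|\psi|\le N^{2B}$ is within $o(1)$ of a polynomial phase of degree $O(B)$ on each cube. So for $N\in\mathcal N$, the function $\chi\psi$ has sum $o(N^D)$ over the intersection of any convex subset of $[-N,N]^D$ with any residue class of bounded modulus.

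For general $N$ and $|\psi|\le N^B$, apply Lemma \ref{tk} to $\chi\psi$ with $I=[\kappa\log N,\frac1{10}\log N]$. Up to an error that tends to zero with $\kappa$, it expresses $\E_{R_N}1_P\chi\psi$ as an average of normalized sums of the above kind at the scales $N/2^j$. All but $o(\log N)$ of these scales lie within a bounded factor of a large enough element of $\mathcal N$. So $\chi$ is strongly aperiodic. This completes the proof of Theorem \ref{main}. \qed

\end{document}
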